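\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\oL}{\overline{L}}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\bnd}{bnd}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{\Large\bf An Identification of the Poisson Boundary for Quotients of Wreath Products and Its Application to Abelian-by-$\Z^3$ Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\footnotesize\textbf{SUMMARY.}} Many metabelian groups are known to have a nontrivial Poisson boundary through entropy arguments which do not say what the boundary is. We identify it for every finitely supported random walk with transient projection on $M\rtimes\Z^d$, where $M$ is any finitely generated $\Z[\Z^d]$-module whose dual action has completely positive entropy. The boundary point is the limit lamp configuration of a lift of the walk to a wreath product, taken modulo the configurations that agree on each large box with a relation of polynomial size. No atorality condition is needed. As an application, we determine the Poisson boundary of every simple random walk on every finitely generated abelian-by-$\Z^3$ group, and hence on every metabelian group with three generators.
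\end{quote}

\section{Introduction and results}

This article is concerned with the problem of describing the Poisson boundary of a random walk on a metabelian group, which Kaimanovich and Vershik \cite{KV} raised for lamplighter groups. On a wreath product the answer is the final state of the lamps. On a quotient of a wreath product the state of a single lamp has in general no meaning, and a different answer is needed. Theorem \ref{main} in the next subsection gives one for a large class of semidirect products of any rank. Theorem \ref{three} in Subsection 1.2 then shows that this class accounts for everything when the base is $\Z^3$, the first rank in which a simple random walk can have a nontrivial boundary.

\subsection{Semidirect products and lamp configurations}

Let $R=\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$ and write $u^x=u_1^{x_1}\cdots u_d^{x_d}$ for $x\in\Z^d$. Consider a finitely generated $R$-module with a fixed presentation $M=R^s/L$, and the group
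$$G=M\rtimes\Z^d,\qquad (a,y)(a',y')=(a+u^ya',\,y+y').$$
We call the elements of $\cC=(\Z^s)^{\Z^d}$ \emph{configurations} and those of $L$ \emph{relations}. Thus $R^s$ consists of the finitely supported configurations, and multiplication by a polynomial is convolution. Let $|x|$ be the maximum norm and $B_r=\{x\in\Z^d:|x|\le r\}$. For $\lambda\in R^s$, let $\size(\lambda)$ be the least integer $n\ge1$ with $\supp\lambda\subset B_n$ and $\|\lambda\|_\infty\le n$.

The \emph{polynomial closure} $\oL$ of $L$ is the set of all $\psi\in\cC$ for which there are $C<\infty$ and $\lambda_r\in L$ with
\begin{equation}\label{closure}
\lambda_r=\psi\ \text{ on }B_r\quad\text{and}\quad\size(\lambda_r)\le r^C\qquad\text{for all large }r.
\end{equation}
It is a shift-invariant Borel subgroup of $\cC$ containing $L$. Hence $G$ acts on $\cC/\oL$ by $(a,y)\psi=a+u^y\psi$.

Let $\mu$ be a finitely supported probability measure on $G$, whose support need not generate $G$. Let $g_1,g_2,\dots$ be the coordinates of $(\Omega,\PP)=(\supp\mu,\mu)^{\mathbb N}$ and put $X_n=g_1\cdots g_n$. After fixing a lift for each element of $\supp\mu$, we can write $g_j=(b_j+L,y_j)$ with $b_j\in R^s$. Then $X_n=(\ph_n+L,S_n)$, where
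$$S_n=\sum_{j=1}^ny_j\quad\text{and}\quad\ph_n=\sum_{j=1}^nu^{S_{j-1}}b_j .$$
So the $\ph_n$ are the partial sums of a perpetuity with values in $R^s$. If $(S_n)$ is transient, they stabilize a.s.\ at every site, with a limit $\ph_\infty\in\cC$.

The \emph{Poisson boundary} is a standard Borel space $\mathbf B$ together with a Borel map $\bnd:\Omega\to\mathbf B$ that generates, up to null sets, the tail $\sigma$-field $\cT=\bigcap_n\sigma(X_n,X_{n+1},\dots)$. Let $\nu$ be the law of $\bnd$. If $(S_n)$ is recurrent, the walk keeps returning to an abelian subgroup and the boundary is trivial; see \cite{KV}, \cite{Kai91}. We write $H_n$ for the Shannon entropy of $X_n$ and $h=\lim H_n/n$.

Call a prime ideal of $R$ \emph{null} if it is not principal or if it contains $u^z-1$ for some $z\ne0$. Our assumption on the module is:
\begin{equation}\label{cpe}
\text{no associated prime ideal of $M$ is null.}
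\end{equation}
By \cite{LSW}, this means that the $\Z^d$-action on the dual group of $M$ has completely positive entropy. We shall not use this interpretation.

\begin{thm}\label{main}
Suppose (\ref{cpe}), and let $\mu$ be finitely supported with $(S_n)$ transient. Then there is a Borel set $\Omega_0$ with $\PP(\Omega_0)=1$ such that, for all $\omega,\omega'\in\Omega_0$,
\begin{equation}\label{same}
\bnd(\omega)=\bnd(\omega')
\end{equation}
holds if, and only if,
\begin{equation}\label{congr}
\ph_\infty(\omega)-\ph_\infty(\omega')\in\oL .
\end{equation}
Moreover, $H_n=nh+O(n^{1-c})$ with $c=1/(8d+12)$.
\end{thm}

In other words, $\ph_\infty+\oL$ is the boundary point of the path.

For wreath products over $\Z^d$ and their subgroups, such as the free metabelian groups, the boundary was identified by Erschler \cite{Ers} for $d\ge5$, by Lyons and Peres \cite{LP} for $d\ge3$, and by Frisch and Silva \cite{FS} for all measures of finite entropy with stabilizing lamps. For polycyclic groups and groups of rational matrices it was identified by Kaimanovich \cite{Kai91} and by Brofferio and Schapira \cite{BS}. In the solvable groups of the latter two kinds, a finitely supported walk needs a drift to have a nontrivial boundary.

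The main examples beyond these are $M=R/fR$ with $f$ irreducible and not dividing any $u^z-1$, $z\neq0$. Erschler and Frisch \cite{EF} and Erschler, Frisch and Rychnovsky \cite{EFR} proved that many of the corresponding linear groups have a nontrivial boundary, for instance those with $d=3$ and $f=u_3-2$ or $f=1+u_1-u_2$. Their arguments rest on lower bounds for the entropy, and we have found no description of these boundaries in the literature. Theorem \ref{main} applies to every such $f$. This includes the \emph{toral} polynomials, whose zero set in the unit torus has dimension $d-1$, such as
$$u_1^4-u_1^3-u_1^2-u_1+1\qquad\text{or}\qquad 3+\sum_{i=1}^3(u_i+u_i^{-1}).$$

\subsection{Abelian-by-$\Z^d$ groups}

Now let $\Gamma$ be any finitely generated group with an abelian normal subgroup $A$ such that $\Gamma/A=\Z^d$. Conjugation makes $A$ a finitely generated $R$-module. Let $A_0$ be the submodule of all elements that are annihilated by some product of null primes.

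\begin{prop}\label{embed}
There is a finitely generated $R$-module $M$ satisfying (\ref{cpe}) and a homomorphism $\Gamma\to M\rtimes\Z^d$ with kernel $A_0$ which commutes with the projections onto $\Z^d$.
\end{prop}

As Theorem \ref{main} does not require $\mu$ to generate $G$, it describes the boundary of $\Gamma$ whenever $A_0=0$, whether or not the extension splits. For $d=3$ we can dispense with any condition on $A$.

\begin{thm}\label{three}
Let $d=3$, and let $\mu$ be a finitely supported probability measure which generates $\Gamma$ as a semigroup and whose projection to $\Z^3$ has mean zero. Then every bounded $\mu$-harmonic function is constant on the cosets of $A_0$. Consequently, the Poisson boundary of $(\Gamma,\mu)$ is given by $\ph_\infty+\oL$, formed for the image of the walk under the homomorphism of Proposition \ref{embed}.
\end{thm}

The abelianization of a metabelian group with three generators is either $\Z^3$ or of rank at most two. In the second case every simple random walk has a recurrent projection and a trivial boundary. So the boundary is determined for all simple random walks on all these groups, with respect to any finite generating set. We do not treat infinitely supported measures. For $d\ge4$, or in the presence of a drift, $A_0$ may act nontrivially on the boundary, and we then identify only the boundary of $\Gamma/A_0$.

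Let us comment on the method. One would like to make the perpetuity converge by testing it against a rapidly decaying character of $M$, that is, a summable homoclinic point of the dual action. For toral $f$ there is no such character apart from zero \cite[Theorem 3.2]{LSV}. We use instead functionals of finite range which are only \emph{approximately} trivial on relations, with an exponentially small error. They determine $X_n$ up to $O(n^{1-c})$ units of entropy; this step adapts the pin-down method of \cite{CFFT} and \cite{FS}. They are not tail measurable, however, so that Kaimanovich's conditional entropy criterion \cite{Kai00} does not apply. We add independent noise to hide their error and run the chain rule argument behind that criterion at a finite scale. The power saving in the entropy then produces the polynomial bound in (\ref{closure}).

The functionals are constructed in Section 2, and Section 3 contains the entropy estimates. Theorem \ref{main} is proved in Section 4, and Proposition \ref{embed} and Theorem \ref{three} in Section 5. The letter $C$ stands for finite constants which may depend on the module, its presentation, the measure and the lifts, and may change from line to line.

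\section{Properties of the modules involved}

Condition (\ref{cpe}) is in force throughout Sections 2 to 4. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ of a Laurent polynomial refer to its coefficients.

\begin{lemma}\label{structure}
There are row vectors $\alpha_1,\dots,\alpha_t\in R^s$ and $F_1,\dots,F_t\in R$ such that
$$L=\{\psi\in R^s:\ \alpha_i\psi\in F_iR\ \text{ for }i=1,\dots,t\},$$
where each $F_i$ is either $0$ or a power of an irreducible $f_i$ for which $f_iR$ is not null.
\end{lemma}

\begin{proof}
By primary decomposition, $M$ embeds into a finite direct sum of finitely generated modules $M'$, each having a single associated prime $\fp$, which is also associated to $M$. By (\ref{cpe}), $\fp=fR$ with $f=0$ or $f$ irreducible. The module $M'$ embeds into its localization at $\fp$. Since $R_\fp$ is a field or a discrete valuation ring, this localization is a finite direct sum of modules $R_\fp/f^eR_\fp$ with $e\ge1$, and these contain $R/f^eR$. Multiplication by a common denominator of the generators of $M'$, which is a unit of $R_\fp$, maps $M'$ injectively into the sum of the $R/f^eR$. Thus $M$ embeds into some $\bigoplus_iR/F_iR$. Lifting the components of this map to $R^s$ gives the $\alpha_i$.
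\end{proof}

\begin{lemma}\label{division}
For each nonzero $F\in R$ there is $C$ such that $\|m\|_\infty\le C\size(Fm)^C$ for all $m\in R$.
\end{lemma}

\begin{proof}
Put $n=\size(Fm)$. The extreme exponents of each variable add under multiplication, so $\supp m\subset B_{n+C}$. Let $\hat m$ and $\hat F$ be the corresponding trigonometric polynomials. By Bernstein's inequality, $|\hat m|\ge\frac12\sup|\hat m|$ on some cube of radius $c_0/n$, provided the constant $c_0>0$ is small enough.

At every point some derivative of $\hat F$ is nonzero. By compactness there is an integer $D$ such that the derivatives of order at most $D$ have no common zero. Taylor's formula and the equivalence of norms on polynomials of degree at most $D$ now show that $\sup|\hat F|\ge\varepsilon^D/C$ on every cube of sufficiently small radius $\varepsilon$. Therefore
$$\|m\|_\infty\le\sup|\hat m|\le Cn^D\sup|\hat F\hat m|\le Cn^{D+d+1}.\qedhere$$
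\end{proof}

The next lemma uses the congruence $F(u^p)\equiv F^p\pmod p$, where $u^p=(u_1^p,\dots,u_d^p)$. Its combination with a Vandermonde argument is borrowed from Kari and Szabados \cite{KS}.

\begin{lemma}\label{small}
Let $F=f^e$, where $f$ is irreducible and $fR$ is not null. Then there are $q\in R\setminus fR$ and a Laurent polynomial $v$ with real coefficients such that $\|q-vF\|_1\le1/2$.
\end{lemma}

\begin{proof}
If $f$ is a unit times a prime number, take $q=1$ and $v=1/F$. Otherwise the domain $R/fR$ has characteristic zero. We claim that $f\nmid f(u^p)$ for arbitrarily large primes $p$.

Suppose that $f\mid f(u^p)$ for all primes $p>p_0$. The set of all $n\ge1$ with $f\mid f(u^n)$ is closed under multiplication, so it contains $1+jN$ for $N=p_0!$ and all $j\ge0$. Writing $f=\sum_xf_xu^x$, we obtain in $R/fR$
$$\sum_{x\in\supp f}f_xu^x\,(u^{Nx})^j=0,\qquad j=0,1,\dots$$
The elements $u^{Nx}$ are distinct in $R/fR$ because $fR$ is not null, and the $f_xu^x$ are nonzero. This contradicts the invertibility of the Vandermonde matrix.

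Now choose a prime $p\ge2\|F\|_1$ with $f\nmid f(u^p)$ and put
$$q=\frac{F(u^p)-F^p}{p}\in R,\qquad v=-\frac{F^{p-1}}{p}.$$
Then $q-vF=F(u^p)/p$ has $\ell^1$-norm at most $1/2$. If $f$ divided $q$, it would divide $F(u^p)=f(u^p)^e$, which is not the case.
\end{proof}

Let $\T=\mathbb R/\Z$. For a family $\xi$ of elements of $\T$, let $\|\xi\|$ be the supremum of their distances from $0$.

\begin{prop}\label{char}
There are $\kappa\in\mathbb N$, $\delta\in(0,1/2)$, $C<\infty$ and additive maps $T_k:\cC\to(\T^{\kappa k})^{\Z^d}$, $k\ge1$, which commute with shifts and have the following properties:
\begin{itemize}
\item[\rm(P1)] $T_k\psi(x)$ depends only on the restriction of $\psi$ to $x+B_{\kappa k}$.
\item[\rm(P2)] $\|T_k\lambda\|\le C2^{-k}\size(\lambda)^C$ for all $\lambda\in L$.
\item[\rm(P3)] If $\psi\in R^s$, $\|\psi\|_\infty\le\delta2^k$ and $\|T_k\psi\|\le\delta$, then $\psi\in L$.
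\end{itemize}
\end{prop}

\begin{proof}
Take $\alpha_i$ and $F_i$ from Lemma \ref{structure}, and fix $\delta<1/2$ such that $\delta(\|\alpha_i\|_1+\|F_i\|_1)<1$ for all $i$. Each $i$ contributes some coordinates to $T_k$, and unused coordinates are set to zero. We drop the index $i$ and put $\chi=\alpha\psi$. For (P3) we must show that $\chi\in FR$.

If $F=0$, take the $k$ coordinates $2^{-j}\chi\bmod1$, $j=1,\dots,k$. They vanish for $\psi\in L$. In the situation of (P3) we have $\|\chi\|_\infty<2^k$, so at a site where $\chi\ne0$ one of them would equal $1/2$. Hence $\chi=0$.

If $F\ne0$, take $q$ and $v$ from Lemma \ref{small} and put $w=q-vF$ and $v_k=v\sum_{j=0}^{k-1}q^jw^{k-1-j}$. Then $\supp v_k\subset B_{Ck}$,
\begin{equation}\label{identity}
v_kF=q^k-w^k\quad\text{and}\quad\|w^k\|_1\le2^{-k}.
\end{equation}
We take the single coordinate $v_k\chi\bmod1$. If $\psi\in L$, then $\chi=Fm$ with $m\in R$, and $v_k\chi\equiv-w^km\pmod 1$. So (P2) follows from Lemma \ref{division}.

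In the situation of (P3), write $v_k\chi=m+\varepsilon$ with $m\in R$ and $\|\varepsilon\|_\infty\le\delta$. By (\ref{identity}),
$$q^k\chi-Fm=w^k\chi+F\varepsilon .$$
The left side has integer coefficients, and those of the right side are bounded by $\delta(\|\alpha\|_1+\|F\|_1)<1$. Hence $q^k\chi=Fm$. As $R$ is factorial and $q$ is coprime to $F$, we get $\chi\in FR$. Finally, (P1) holds if $\kappa$ is large enough.
\end{proof}

\section{Auxiliary results}

Let $\mu$ be as in Theorem \ref{main}. Fix an integer $\ell\ge\kappa$ which bounds all possible values of $|y_j|$ and $\size(b_j)$. We shall use the estimate
\begin{equation}\label{ball}
\PP\{|S_n|\le r\}\le Cr^{d+1}n^{-3/2},\qquad n,r\ge1 .
\end{equation}
If $\E y_1=0$, transience forces the steps to span at least three dimensions, and (\ref{ball}) follows from the standard bound $\sup_x\PP\{S_n=x\}\le Cn^{-3/2}$; see \cite{Spi}. If $\E y_1\ne0$, the probability is exponentially small in $n$ when $n/r$ exceeds a suitable constant, and otherwise (\ref{ball}) is trivial.

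We recall some facts about the mutual information $I$; see \cite{KV}. Put $W_m=(g_1,\dots,g_m)$. For $N\ge m$, let $\pi_{m,N}$ be the conditional law of $W_m$ given $X_N$. It is also the conditional law given $(X_N,X_{N+1},\dots)$, so it converges a.s.\ to the conditional law $\pi_m$ given $\cT$. The differences $H_N-H_{N-1}$ decrease to $h$, and
\begin{equation}\label{info}
I(W_m;X_N)=H_N-H_{N-m}\ \downarrow\ I(W_m;\cT)=mh\qquad(N\to\infty).
\end{equation}
For $\sigma$-fields $\mathcal G\subset\mathcal H$, the inequalities of Pinsker and Jensen give
\begin{equation}\label{pinsker}
\E\big\|\PP(W_m\in\cdot\,|\mathcal H)-\PP(W_m\in\cdot\,|\mathcal G)\big\|_1
\le\big(2I(W_m;\mathcal H)-2I(W_m;\mathcal G)\big)^{1/2}.
\end{equation}

From now on, $c=1/(8d+12)$ and $k=k(n)=\lceil n^{2c}\rceil$. Note that $k\le n$ and that $2^{-k}$ tends to zero faster than any power of $n$.

\begin{lemma}\label{pin}
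Let $n\le N\le\infty$, and let $Y=(Y(x))_{x\in B_{3\ell n}}$ be a random field, possibly defined on an extension of $\Omega$, such that
$$\|Y(x)-T_k\ph_N(x)\|\le\delta/2\qquad\text{for all }x\in B_{3\ell n}.$$
Then $H(X_n|Y)\le Cn^{1-c}$, where $C$ does not depend on $n$, $N$ or $Y$.
\end{lemma}

\begin{proof}
We may assume $n\geq2$ to be so large that $2\ell n\le\delta2^k$. Let $\mathcal I$ be the set of multiples of $k$ in $[0,n)$, and let $\Sigma=(S_i)_{i\in\mathcal I\cup\{n\}}$. Then $H(\Sigma)\le C(n/k)\log n$. With $\rho=2\ell k$, put
$$V=\bigcup_{i\in\mathcal I}(S_i+B_\rho),\qquad D=\{x\in V:\ |x-S_j|\le\rho\text{ for some }j\ge n\}.$$
The set $V$ is determined by $\Sigma$ and contained in $B_{3\ell n}$. By (P1), $T_k(u^{S_{j-1}}b_j)$ is supported in $S_{j-1}+B_{\ell+\kappa k}$. Therefore
\begin{equation}\label{regions}
T_k\ph_n=0\ \text{ outside }V\quad\text{and}\quad T_k\ph_n=T_k\ph_N\ \text{ on }V\setminus D.
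\end{equation}
From (\ref{ball}) we infer
$$\E|D|\le|B_\rho|\sum_{i<n}\sum_{j\ge n}\PP\{|S_j-S_i|\le2\rho\}\le Ck^{2d+1}n^{1/2}.$$

Let $\Lambda$ be the list of all $x\in D$ together with the values $T_k\ph_n(x)$, each coordinate being rounded to a fixed finite $\delta/2$-net of $\T$. One entry can be written with $Ck\log n$ bits, so
$$H(\Lambda)\le Ck\log n\,(1+\E|D|)\le Ck^{2d+2}n^{1/2}\log n .$$

By (\ref{regions}), the triple $(Y,\Sigma,\Lambda)$ determines a field $\xi$ on $\Z^d$ with $\|\xi-T_k\ph_n\|\le\delta/2$. If $\psi\in R^s$ satisfies $\|\psi\|_\infty\le\ell n$ and $\|\xi-T_k\psi\|\le\delta/2$, then $\psi-\ph_n\in L$ by (P3). Since $\ph_n$ itself is such a $\psi$ and $S_n$ is part of $\Sigma$, the triple determines $X_n$. Hence
$$H(X_n|Y)\le H(\Sigma)+H(\Lambda)\le Cn^{1-2c}\log n,$$
where we have used $2c(2d+2)+1/2=1-2c$.
\end{proof}

For each possible value of $X_n$, fix one of the possible values of $\ph_n$ that go with it. This defines a random configuration $\widetilde\ph_n$ which is a function of $X_n$ and satisfies
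\begin{equation}\label{rep}
\ph_n-\widetilde\ph_n\in L,\qquad\size(\ph_n-\widetilde\ph_n)\le2\ell n .
\end{equation}

\begin{lemma}\label{rate}
We have $nh\le H_n\le nh+Cn^{1-c}$ for all $n\geq1$, and
\begin{equation}\label{posterior}
\E\|\pi_{m,N}-\pi_m\|_1\le C(mN^{-c})^{1/2}\qquad\text{for all }N\ge2m .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{rep}) and (P2), Lemma \ref{pin} applies for large $n$ with $N=2n$ and $Y=T_{k(n)}\widetilde\ph_{2n}$. As this field is a function of $X_{2n}$,
$$2H_n-H_{2n}=H(X_n|X_{2n})\le Cn^{1-c},$$
and this holds for all $n$ after enlarging $C$. Consequently,
$$0\le\frac{H_n}{n}-h=\sum_{j\ge0}\Big(\frac{H_{2^jn}}{2^jn}-\frac{H_{2^{j+1}n}}{2^{j+1}n}\Big)\le Cn^{-c}.$$
Since the increments of $(H_n)$ are nonincreasing, it follows for $N\ge2m$ that
$$H_N-H_{N-m}\le m\,\frac{H_{N-m}}{N-m}\le mh+CmN^{-c}.$$
Now (\ref{info}) and (\ref{pinsker}) yield (\ref{posterior}).
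\end{proof}

\begin{lemma}\label{cont}
Let $W$ and $W'$ take values in a finite set $\mathcal A$. If the laws of $(W,Y)$ and $(W',Y')$ have total variation distance $\varepsilon$, then
$$|H(W|Y)-H(W'|Y')|\le\varepsilon\log|\mathcal A|-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon).$$
\end{lemma}

\begin{proof}
Couple the two pairs so that they agree with probability $1-\varepsilon$, and let $E$ be the indicator of agreement. Then
$$H(W'|Y')\le H(E)+H(W'|Y',E)\le H(E)+H(W|Y,E)+\varepsilon\log|\mathcal A|.$$
It remains to use $H(W|Y,E)\le H(W|Y)$ and symmetry.
\end{proof}

\section{Proof of Theorem \ref{main}}

The assertion about $H_n$ is contained in Lemma \ref{rate}. Let $(\PP_\beta)_{\beta\in\mathbf B}$ be the disintegration of $\PP$ over $\bnd$. We prove each implication on a Borel set of probability one and take for $\Omega_0$ the intersection of the two sets.

\medskip\noindent
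\emph{Sufficiency of (\ref{congr})}. For given $n$, let $U(x)$, $x\in\Z^d$, be i.i.d., uniform on $[-\delta/2,\delta/2]^{\kappa k}\subset\T^{\kappa k}$ and independent of the walk. For $\psi\in\cC$ define the noisy observation
$$O_n(\psi)=\big(T_k\psi(x)+U(x)\big)_{x\in B_{4\ell n}}.$$
A shift by $t$ changes the uniform law on an arc of length $\delta$ by at most $\|t\|/\delta$ in total variation. So if $\psi-\psi'$ agrees on $B_{5\ell n}$ with some $\lambda\in L$, then (P1) and (P2) give
\begin{equation}\label{tv}
d_{\rm TV}\big(O_n(\psi),O_n(\psi')\big)\le Cn^{d+1}2^{-k}\size(\lambda)^C .
\end{equation}

Fix $m\ge1$. We first show that
\begin{equation}\label{lower}
\liminf_{n\to\infty}I\big(W_m;O_n(\ph_\infty)\big)\ge mh .
\end{equation}
Let $Y$ be the restriction of $O_n(\ph_\infty)$ to $B_{3\ell n}$, and let $J=\lceil n/m\rceil$. By Lemma \ref{pin} and the chain rule,
\begin{equation}\label{chain}
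nh-Cn^{1-c}\le I(X_n;Y)\le I(W_{Jm};Y)=\sum_{j=0}^{J-1}I(g_{jm+1},\dots,g_{jm+m};Y\,|\,W_{jm}).
\end{equation}
We have $\ph_\infty=\ph_{jm}+u^{S_{jm}}\ph_\infty^{(j)}$, where $\ph_\infty^{(j)}$ is the limit configuration formed from $g_{jm+1},g_{jm+2},\dots$ Given $W_{jm}$, subtract $T_k\ph_{jm}$ from $Y$ and shift the result by $-S_{jm}$. This invertible operation turns $Y$ into the restriction to $B_{3\ell n}-S_{jm}$ of $T_k\ph_\infty^{(j)}$ plus i.i.d.\ noise. Since $jm<n$, this window lies in $B_{4\ell n}$. Hence each summand in (\ref{chain}) is at most $I(W_m;O_n(\ph_\infty))$, and (\ref{lower}) follows.

Next consider
$$\widetilde O_n=O_n(\ph_\infty-\ph_n+\widetilde\ph_n).$$
This is measurable with respect to $\mathcal H_n=\sigma(U,X_n,X_{n+1},\dots)$, because $\ph_\infty-\ph_n$ is a function of $S_n$ and $g_{n+1},g_{n+2},\dots$ By (\ref{rep}) and (\ref{tv}), applied for each fixed $\omega$,
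\begin{equation}\label{joint}
d_{\rm TV}\big((\omega,O_n(\ph_\infty)),(\omega,\widetilde O_n)\big)\to0 .
\end{equation}
Lemma \ref{cont} therefore shows that (\ref{lower}) also holds for $\widetilde O_n$. On the other hand, the conditional law of $W_m$ given $\mathcal H_n$ is $\pi_{m,n}$, and $I(W_m;\mathcal H_n)\to mh$ by (\ref{info}).

Let $K_n(o)$ be a Borel version of $\PP(W_m\in\cdot\,|\widetilde O_n=o)$. From (\ref{pinsker}) and $\pi_{m,n}\to\pi_m$ we conclude that $\E\|K_n(\widetilde O_n)-\pi_m\|_1\to0$. By (\ref{joint}), the same is true with $O_n(\ph_\infty)$ in place of $\widetilde O_n$. Averaging over the noise only, define
$$\Phi_n(\psi)=\E K_n(O_n(\psi)),\qquad\psi\in\cC .$$
By Jensen's inequality, $\Phi_n(\ph_\infty)\to\pi_m$ in mean, and thus a.s.\ along a deterministic subsequence. Moreover, (\ref{closure}) and (\ref{tv}) imply
\begin{equation}\label{invariant}
\|\Phi_n(\psi)-\Phi_n(\psi')\|_1\to0\qquad\text{whenever }\psi-\psi'\in\oL .
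\end{equation}

Almost every $\omega$ has the following three properties: the above convergence along subsequences holds for all $m$; for all $m$, $\pi_m(\omega)$ is the law of $W_m$ under $\PP_{\bnd(\omega)}$; and $\PP_{\bnd(\omega)}$ is concentrated on $\{\bnd=\bnd(\omega)\}$. If two such paths satisfy (\ref{congr}), then $\pi_m(\omega)=\pi_m(\omega')$ for all $m$ by (\ref{invariant}). So $\PP_{\bnd(\omega)}=\PP_{\bnd(\omega')}$, which gives (\ref{same}).

\medskip\noindent
\emph{Necessity of (\ref{congr})}. Let $\mathbf Q=\int\PP_\beta\otimes\PP_\beta\,\nu(d\beta)$ be the law of two paths which are conditionally i.i.d.\ given the boundary point. Let $\mathbf Q_N$ be the law of two paths which are conditionally i.i.d.\ given $X_N$. Primes refer to the second path. For an integer $r\ge2$ put
$$m=r^{2d+6}\quad\text{and}\quad N=\lceil(mr^4)^{1/c}\rceil\ge2m.$$
By (\ref{ball}),
\begin{equation}\label{stable}
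\PP\{|S_j|\le r+\ell\text{ for some }j\ge m\}\le Cr^{d+1}m^{-1/2}=Cr^{-2}.
\end{equation}
Outside the event in (\ref{stable}), $\ph_m$, $\ph_N$ and $\ph_\infty$ coincide on $B_r$.

Let $E_r$ be the event that $\ph_m-\ph_m'$ agrees on $B_r$ with a relation of size at most $2\ell N$. Under $\mathbf Q_N$ we have $X_N=X_N'$, so $\ph_N-\ph_N'$ is a relation of size at most $2\ell N$. Thus $\mathbf Q_N(E_r^c)\le Cr^{-2}$ by (\ref{stable}).

The event $E_r$ depends only on $(W_m,W_m')$. The law of this pair is $\E(\pi_{m,N}\otimes\pi_{m,N})$ under $\mathbf Q_N$ and $\E(\pi_m\otimes\pi_m)$ under $\mathbf Q$. Hence (\ref{posterior}) yields
$$\mathbf Q(E_r^c)\le Cr^{-2}+2\,\E\|\pi_{m,N}-\pi_m\|_1\le Cr^{-2}.$$
By (\ref{stable}) and the Borel--Cantelli lemma, $\mathbf Q$-a.s.\ the configuration $\ph_\infty-\ph_\infty'$ agrees on $B_r$ with a relation of size at most $2\ell N$, for all large $r$. As $N$ grows polynomially in $r$, this means that $\ph_\infty-\ph_\infty'\in\oL$.

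By Fubini's theorem, almost every $\omega$ satisfies
$$\PP_{\bnd(\omega)}\{\ph_\infty\in\ph_\infty(\omega)+\oL\}=1 .$$
If two such paths have the same boundary point, their cosets have full measure under the same law and must be equal.\hfill$\square$

\begin{rem}\rm
The proof shows that $\cT$ is generated, up to null sets, by the $\oL$-invariant Borel functions of $\ph_\infty$. Indeed, each of these is $\PP_\beta$-a.s.\ constant for almost all $\beta$, and each $\pi_m$ is of this form by (\ref{invariant}).
\end{rem}

\begin{rem}\rm
The passage from $L$ to $\oL$ creates no new finitely supported relations. For if $\psi\in\oL\cap R^s$, then $T_k\psi$ vanishes outside $B_{\kappa k+\size(\psi)}$ and agrees on this box with $T_k\lambda_r$, where $r=2\kappa k+\size(\psi)$. So $\|T_k\psi\|\to0$ as $k\to\infty$ by (P2), and $\psi\in L$ by (P3). Thus $M$ acts freely on $\cC/\oL$.
\end{rem}

\section{Null primes and the results for $\Gamma$}

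\subsection{Proof of Proposition \ref{embed}}

As $A_0$ is finitely generated, it is annihilated by a single product of null primes. If $\fp$ is null and $\fp a\subset A_0$, it follows that $a\in A_0$. Hence $A/A_0$ has no null associated prime, and after passing to $\Gamma/A_0$ we may assume $A_0=0$.

The Kaloujnine--Krasner theorem embeds $\Gamma$ into the unrestricted wreath product $A^{\Z^d}\rtimes\Z^d$, compatibly with the projections onto $\Z^d$. The first components of finitely many generators of $\Gamma$ generate an $R$-module $M_1$ such that $\Gamma\subset M_1\rtimes\Z^d$ and $\Gamma\cap M_1=A$. Choose a submodule $N\subset M_1$ which is maximal with $N\cap A=0$, and put $M=M_1/N$. Then $\Gamma$ embeds into $M\rtimes\Z^d$, and every nonzero submodule of $M$ meets $A$ nontrivially. Applying this to a submodule isomorphic to $R/\fp$, we see that every prime associated to $M$ is associated to $A$. So $M$ satisfies (\ref{cpe}).\hfill$\square$

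\subsection{Two further lemmas}

From now on, $d=3$ and $\mu$ is as in Theorem \ref{three}. The next two lemmas rest on an idea of Erschler and Frisch, their cautiousness criterion \cite{EF}: a centered walk stays in $B_{\varepsilon\sqrt n}$ up to time $n$ with probability bounded away from zero, and it can then produce only few elements.

\begin{lemma}\label{count}
For each null prime $\fp$ there is $C$ with the following property. For $\varepsilon\in(0,1/2)$ and all large $n$, the polynomials $\psi\in R$ with $\supp\psi\subset B_{\varepsilon\sqrt n}$ and $\|\psi\|_1\le n$ lie in at most $e^{C\varepsilon n}$ classes modulo $\fp$.
\end{lemma}

\begin{proof}
Put $r=\lceil\varepsilon\sqrt n\,\rceil$. There are three cases.

\emph{Case 1: $u^z-1\in\fp$ for some $z\ne0$.} The class of $\psi$ is determined by the sums of its coefficients over the cosets of $\Z z$. At most $K=\lceil Cr^2\rceil$ cosets meet $B_r$. The number of vectors in $\Z^K$ of $\ell^1$-norm at most $n$ does not exceed
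$$2^K\binom{n+K}{K}\le\exp\big(C\varepsilon^2\log(1/\varepsilon)\,n\big).$$

\emph{Case 2: $\fp$ is not principal and contains a prime number $p$.} Then $\fp$ also contains some $g\not\equiv0\pmod p$. Among the polynomials over $\mathbb F_p$ supported in $B_r$, the multiples of $g$ have codimension at most $|B_r|-|B_{r-C}|\le Cr^2$. So there are at most $p^{Cr^2}$ classes.

\emph{Case 3: $\fp$ is not principal and $\fp\cap\Z=0$.} Since $R$ is factorial, $\fp$ has height at least two, and $R/\fp$ has transcendence degree at most one over $\Q$. It therefore embeds into a finite extension of $\Q(t)$, and thus into a matrix ring over $\Q(t)$. Let $\Delta\in\Z[t]$ be a common denominator of the matrices representing the $u_i^{\pm1}$. The matrix of $\psi$, multiplied by $\Delta^{3r}$, has entries in $\Z[t]$ of degree at most $Cr$ with coefficients bounded by $nC^r$. This leaves at most $\exp(Cr^2+Cr\log n)$ possibilities.
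\end{proof}

Recall that $\Gamma$ acts on $\mathbf B$, and that the boundary point $\beta$ of the walk satisfies $\beta=X_n\beta_n$ a.s., where $\beta_n$ is the boundary point formed from $g_{n+1},g_{n+2},\dots$ The bounded harmonic functions are those of the form
\begin{equation}\label{poisson}
\Psi(g)=\int_{\mathbf B}\zeta(g\beta)\,\nu(d\beta),\qquad\zeta\in L^\infty(\mathbf B,\nu).
\end{equation}

\begin{lemma}\label{fix}
If $a\in A$ is annihilated by a null prime $\fp$, then $a\nu=\nu$.
\end{lemma}

\begin{proof}
Making the walk lazy and then passing to a convolution power does not change $(\mathbf B,\nu)$. So we may assume that $\supp\mu$ contains $a$ and the identity. We can then generate the steps from three independent i.i.d.\ sequences: $\{0,1\}$-valued $\theta_j$ with $\PP\{\theta_j=1\}>0$, fair coins $\xi_j\in\{0,1\}$, and $\Gamma$-valued $g_j'$, by putting
$$g_j=a^{\xi_j}\ \text{ if }\theta_j=1,\qquad g_j=g_j'\ \text{ if }\theta_j=0 .$$
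Let $\cE=(\theta_j,g_j')_{j\ge1}$, which determines the projected walk $(S_j)$. Given $\cE$, the position $X_n$ is a function of the class of $\sum_{j\le n}\theta_j\xi_ju^{S_{j-1}}$ modulo $\fp$.

Let $Z_n\le2^n$ be the number of values that $X_n$ can take given $\cE$. Then $\log Z_n$ is subadditive over the shift of $\cE$. By Kingman's theorem, $n^{-1}\log Z_n$ converges a.s.\ and in mean to a constant. For each $\varepsilon>0$, Donsker's theorem gives
$$\liminf_{n\to\infty}\PP\Big\{\max_{j\le n}|S_j|\le\varepsilon\sqrt n\Big\}>0 .$$
By Lemma \ref{count}, the constant is at most $C\varepsilon$ for all small $\varepsilon$, so it is zero. Thus $H(X_n|\cE)\le\E\log Z_n=o(n)$.

Given $\cE$ and $X_n$, the point $\beta=X_n\beta_n$ is independent of $\xi_1,\dots,\xi_n$. Hence
$$H(X_n|\cE)\ge I(\xi_1,\dots,\xi_n;\beta\,|\,\cE)=\sum_{j=1}^nI(\xi_j;\beta_{j-1}\,|\,\cE,\xi_1,\dots,\xi_{j-1})=nI(\xi_1;\beta\,|\,\cE).$$
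The first equality holds because $X_{j-1}$ is determined by the conditioning variables. The second holds because the variables with indices at least $j$ are independent of the earlier ones and form a copy of the whole sequence.

It follows that $\xi_1$ and $\beta$ are conditionally independent given $\cE$. On $\{\theta_1=1\}$ we have $\beta=a^{\xi_1}\beta_1$, so on this event $\beta_1$ and $a\beta_1$ have the same conditional law given $\cE$. Integrating over $\{\theta_1=1\}$, which is independent of $\beta_1$, we obtain $\nu=a\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{three}}

Let $N$ be the set of all $a\in A_0$ such that $\Psi(ag)=\Psi(g)$ for all $g\in\Gamma$ and all bounded harmonic $\Psi$. Left translates of harmonic functions are harmonic, so $N$ is a normal subgroup of $\Gamma$. The groups $\Gamma$ and $\Gamma/N$ have the same bounded harmonic functions.

Suppose $N\ne A_0$. Then $A_0/N$ contains an element $a\ne0$ whose annihilator is a prime $\fp$. This prime contains a product of null primes and therefore one of them. A null prime is nonzero, so any strictly larger prime has height at least two and is not principal. Hence $\fp$ is null.

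By Lemma \ref{fix}, applied to $\Gamma/N$, every element $a'$ of the normal subgroup $Ra$ preserves $\nu$. So (\ref{poisson}) gives $\Psi(ga')=\Psi(g)$ for all $a'\in Ra$, all $g$ and all bounded harmonic $\Psi$. By normality, $\Psi(ag)=\Psi(g)$ as well, contrary to the definition of $N$.

Thus $N=A_0$, and the walk on $\Gamma$ has the same Poisson boundary as its image in $\Gamma/A_0$. By Proposition \ref{embed}, this image is a finitely supported walk on a group $M\rtimes\Z^3$ satisfying (\ref{cpe}). Its projection generates $\Z^3$ and is therefore transient. Theorem \ref{main} now completes the proof.\hfill$\square$

\end{document}
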